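# Simple length multiplicity is at most polylogarithmic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a hyperbolic surface of genus $g$ with $\nu$ punctures has $O\big((\log \ell)^{6g-6+2\nu}\big)$ simple closed geodesics of any one length $\ell$. For each fixed surface, this establishes Rivin's bounded multiplicity conjecture up to a polylogarithmic factor. The bound holds for every negatively curved metric on a closed surface, and in that generality we show that it is optimal: a dense set of smooth metrics attains it, up to a factor that grows as slowly as one likes. The proof compares the length lost in a Haken sum of geodesics with the angles at which they cross, and then counts geodesics of length exactly $\ell$ by multicurves of length $O(\log\ell)$.

## 1 Introduction

This paper bounds the number of times that a length can repeat in the simple length spectrum of a surface.

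Throughout, $Y$ is a connected oriented surface of genus $g$ with $\nu$ punctures, and $d=6g-6+2\nu>0$. Either $Y$ carries a complete hyperbolic metric, with cusps and funnels both allowed, or $Y$ is closed and carries a smooth metric of negative curvature. Closed geodesics are unoriented.

**Definition 1.1.** The *multiplicity* $\mathfrak m(Y,\ell)$ is the number of simple closed geodesics on $Y$ whose length equals $\ell$.

**Conjecture 1.2** (Rivin, see [Sch98]). For hyperbolic $Y$, the multiplicities $\mathfrak m(Y,\ell)$ are bounded in terms of the topology of $Y$.

On a generic hyperbolic surface no simple length repeats [MP08]. On special surfaces the multiplicity can be large: Gaster, Martínez-Granado and Simon [GMS26] found multiplicities exponential in $n$ on the principal congruence surfaces $X(n)$. On the modular torus, the bound $\mathfrak m\le 6$ is equivalent to the Markov Unicity Conjecture.

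Upper bounds have been scarce. For once-punctured tori, Doan, Li and Nguyen [DLN26] recently proved $\mathfrak m(Y,\ell)=O((\log \ell)^2)$, using the Farey tree, trace identities and the planar norm of McShane–Rivin [MR95]. For $d>2$, the bounds we know of are polynomial in $\ell$. For example, the effective form [EMM22] of Mirzakhani's count [Mir08] gives $O(\ell^{d-\kappa})$ on closed surfaces, for some $\kappa>0$.

**Theorem 1.3.** *For every $Y$ there is a constant $C_Y$ so that, for all $\ell\ge2$,*
$$\mathfrak m(Y,\ell)\le C_Y(\log \ell)^{6g-6+2\nu}.$$

This does not prove Conjecture 1.2. However, for negatively curved metrics the bound cannot be improved at all.

**Theorem 1.4.** *Let $h$ be a smooth negatively curved metric on a closed surface $S$ of genus $g$, and let $\psi$ be any positive function tending to infinity. Every $C^\infty$-neighborhood of $h$ contains a negatively curved metric $h'$ so that $Y=(S,h')$ satisfies*
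$$\mathfrak m(Y,\ell_j)\ge \frac{(\log \ell_j)^{6g-6}}{\psi(\ell_j)}$$
*along some sequence $\ell_j\to\infty$.*

In particular, the analogue of Conjecture 1.2 fails for metrics arbitrarily close to any closed hyperbolic one. Any improvement of Theorem 1.3 for closed hyperbolic surfaces must use a property that is destroyed by small smooth perturbations of the metric.

### 1.1 Distinct lengths and principal congruence surfaces

There are $\asymp L^d$ simple closed geodesics of length at most $L$, so Theorem 1.3 gives the growth exponent of the simple length set.

**Corollary 1.5.** *For large $L$, the simple closed geodesics of $Y$ have $\gtrsim (L/\log L)^{d}$ distinct lengths in $[0,L]$.*

A simple arc of $\lambda$-length $q$ between distinct cusps of $X(n)$ is enclosed by a simple closed geodesic of trace $n^2q^2-2$ [GMS26, Lemma 2.2]. Each geodesic arises from at most two arcs. This bounds the arc multiplicities studied in that paper.

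**Corollary 1.6.** *For fixed $n\ge3$, the number of simple arcs of $\lambda$-length $q\ge 3$ joining distinct cusps of $X(n)$ is $O_n\big((\log\log q)^{d(n)}\big)$, where $d(n)$ is the value of $d$ for $X(n)$.*

### 1.2 Crossing angles among geodesics of equal length

Fix a geodesic triangulation of $Y$ with $E$ edges, as in §2. Let $x(\gamma)\in\mathbb Z^E$ record how often $\gamma$ crosses each edge. The *rank* of a finite family $\mathcal G$ of simple closed geodesics is the dimension of the span of the vectors $(x(\gamma),1)$, $\gamma\in\mathcal G$. Let $\theta(\mathcal G)$ be the largest angle at which two members cross, measured as in §2, with $\theta(\mathcal G)=0$ if they are pairwise disjoint.

Equality of lengths enters the proof only through the next statement.

**Proposition 1.7.** *There is $C_1$ so that the following holds. Let $\mathcal G'\subset\mathcal G$ be nonempty families of simple closed geodesics, all of the same length $\ell\ge2$. If they have the same rank, then*
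$$\theta(\mathcal G)\le \ell^{C_1}\,\theta(\mathcal G').$$

The idea of playing integrality against an exponentially small failure of linearity, at scale $\log\ell$, is taken from [DLN26], who build on Jarník [Jar26]. In the plane one such step suffices, because a line meets a strictly convex curve at most twice. When $d>2$, one step only confines the solutions to hyperplanes. Proposition 1.7 holds no matter how small $\theta(\mathcal G)$ is, so it can be applied again inside each subspace.

### 1.3 Controlling the number of cases

Fix an integer $m$ and put $M=2m+2$. The *$m$-language* of a nonperipheral simple closed geodesic is the set $\mathcal L$ of sequences of at most $M$ edges that it crosses consecutively, in either direction. A *cycle* of $\mathcal L$ is a bi-infinite periodic sequence $c$, taken up to shift and reversal, whose least period $p_c$ is at most $m$ and whose subwords of length $M$ all lie in $\mathcal L$. Set
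$$W(\mathcal L)=\prod_{c\text{ a cycle of }\mathcal L}\frac m{p_c},$$
where the empty product is $1$. The factor $m/p_c$ accounts for the freedom to spiral around $c$.

**Proposition 1.8.** *For large $m$, the sum of $W(\mathcal L)$ over all $m$-languages is $O(m^d)$.*

**Proposition 1.9.** *There is $C_2$ so that, for $\ell\ge2$ and $m\ge C_2\log \ell$, the number of simple closed geodesics with length $\ell$ and $m$-language $\mathcal L$ is $O(W(\mathcal L))$.*

Together these give Theorem 1.3. Our constants come from compactness arguments on $Y$, which leaves the following open.

**Question 1.10.** For hyperbolic $Y$, can $C_Y$ be chosen to depend only on $g$ and $\nu$?

We set up normal curves and crossing angles in §2. Proposition 1.7 is proved in §3, Proposition 1.8 in §4, and Proposition 1.9 and Theorem 1.3 in §5. The appendix proves Theorem 1.4.

## 2 Background on normal curves and crossing angles

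**Notation on growth.** We write $f\lesssim g$ for $f=O(g)$, and $f\asymp g$ when $f\lesssim g\lesssim f$. All constants may depend on $Y$ and on the triangulation fixed below, but never on $\ell$, on $m$, or on the curves considered.

**Geometry of $Y$.** The curvature $\kappa$ satisfies $-k_2^2\le\kappa\le-k_1^2<0$. We use the following standard facts.

1. A closed geodesic is the unique geodesic, and the shortest curve, in its free homotopy class. It is simple if the class is.
2. Two geodesic segments in the universal cover $\widetilde Y$ with boundedly close endpoints are $O(e^{-k_1s})$-close in $T^1\widetilde Y$ at distance $s$ from their ends.
3. The closure $\Lambda\subset T^1Y$ of the set of vectors tangent to simple closed geodesics is compact and flow invariant. We denote its projection to $Y$ by $K$.
4. There are $\asymp R^d$ simple closed geodesics of length at most $R$, for large $R$. There are $O(R^d)$ isotopy classes of multicurves of length at most $R$ whose components are essential and nonperipheral, parallel components being allowed.

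Fact 4 is in [Mir08] for finite-area hyperbolic metrics. It extends to our other metrics because any two are bi-Lipschitz on compact sets.

**Normal curves.** Given a triangulation, a curve is *normal* if it avoids the vertices, crosses every edge it meets, and leaves each triangle by a side different from the one by which it entered. It need not be simple. Each of its arcs in a triangle cuts off a corner, and the numbers of arcs at the three corners are determined by the numbers of crossings with the three sides. An embedded normal multicurve is determined by its edge crossing numbers, up to isotopy through such multicurves. If the edges are geodesic, every closed geodesic that avoids the vertices is normal.

The next lemma is due to Birman and Series [BS85] in constant curvature. We repeat their argument.

**Lemma 2.1.** *If $Y$ is closed, then $K$ has area zero.*

*Proof.* Take a geodesic triangulation whose vertices lie on no closed geodesic. An embedded normal arc is determined by its corner numbers and by the positions of its two ends among its points on the edges. So the segments of simple closed geodesics of length $O(R)$, running from an edge to an edge, cross only $R^{O(1)}$ different sequences of edges. (A segment that wraps around its geodesic can be pushed off itself.)

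Each point of a simple closed geodesic lies on such a segment at distance at least $R$ from both ends. By Fact 2, $K$ is covered by $R^{O(1)}$ closed strips of length $O(R)$ and width $O(e^{-k_1R})$. Let $R\to\infty$. ∎

We now fix the triangulation. If $\nu=0$, take a geodesic triangulation and move its vertices slightly off $K$. If $\nu>0$, take an ideal triangulation by complete geodesics, which enter any funnels orthogonally to their boundaries. In both cases the triangles lift to convex regions of $\widetilde Y$. A *chord* is a geodesic segment joining two sides of a triangle. Geodesics tangent to $\Lambda$ avoid the vertices and the ends, so they are transverse to the edges. By compactness there are $D,\rho>0$ with the following properties, for lifts of such geodesics.

- **(G1)** They cross edges at angles bounded away from $0$ and $\pi$, and their chords have length $\asymp1$. The preimage of $K$ meets each lifted triangle in a set of diameter at most $D$.
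- **(G2)** Suppose two of them have tangent vectors at distance $\delta<\rho$, with one vector based in a closed triangle $\Delta$. Then both enter $\Delta$ through the same side and leave through the same side, at points $O(\delta)$ apart.

**Words.** A *letter* is an edge together with a direction of crossing, so there are $2E$ letters. A *word* is a nonempty finite sequence of letters read along a normal arc. It *occurs* in a closed normal curve if it is a subword of the periodic sequence read along the curve in one of its two directions. It occurs in a family if it occurs in some member.

A word $w$ can be entered from the left or the right, and can be exited to the left or the right. We write $Lw,\ Rw,\ wL,\ wR$ for these one-letter extensions, and put
$$w^+=LwR,\qquad w^-=RwL.$$
If $\bar w$ denotes the reverse of $w$, the reverse of $w^\pm$ is $\bar w^\pm$. The triangles along $w$ glue to a disk, in which arcs reading $w^+$ and $w^-$ have linked endpoints. Hence
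$$w^+\text{ and }w^-\text{ never both occur in an embedded multicurve.}\tag{1}$$
This is a form of the order condition on languages of interval exchanges [BC07, FHZ22].

**Definition 2.2.** A word $w$ is a *crossing word* of a family $\mathcal G$ of simple closed geodesics if both $w^+$ and $w^-$ occur in $\mathcal G$. It is *minimal* if none of its proper subwords is a crossing word of $\mathcal G$.

**Lemma 2.3.** *A minimal crossing word of $\mathcal G$ is a prefix of every crossing word of $\mathcal G$ with the same first letter, and a suffix of every one with the same last letter.*

*Proof.* Let $w$ be minimal, let $v$ be a crossing word with the same first letter, and let $u$ be their longest common prefix. If $u$ is neither $v$ nor $w$, then one of these begins with $uL$ and the other with $uR$. All of $Lv,Rv,Lw,Rw$ occur, so both $u^+$ and $u^-$ occur. Thus $u$ is a crossing word in every case, and minimality gives $u=w$. Reversal gives the statement about suffixes. ∎

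We also need the theorem of Fine and Wilf [FW65]: two periodic sequences, of periods $p$ and $q$, that agree in $p+q$ consecutive places are equal. Thus
$$\text{a word of length}\ge2m\text{ has at most one bi-infinite extension with a period}\le m.\tag{2}$$

**Crossing angles.** Suppose that lifts of two simple closed geodesics cross at $p$. Their chords in a triangle containing $p$ meet a common side. Orient both so that they cross this side in the same direction. The *angle* of the crossing is the angle in $(0,\pi)$ between the oriented tangent vectors at $p$. Its *word* $w$ is the maximal run of edges, containing this side, that the two lifts cross together. The word is finite because the lifts diverge, and it is well defined up to reversal.

The lifts cross exactly once in the disk formed by the triangles along $w$, so one reads $w^+$ and the other reads $w^-$. Conversely, every crossing word of $\mathcal G$ is the word of a crossing between two members of $\mathcal G$.

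**Lemma 2.4.** *There are $C_3,\delta_1>0$ with the following property. If two crossings have words $w,w'$ and angles $\omega,\omega'$, and $w$ is a subword of $w'$, then*
$$\omega'\le C_3\,e^{-\delta_1(|w'|-|w|)}\,\omega.$$

*Proof.* For $p,q\in\widetilde Y$ at distance $s$, let $j$ solve $j''+\kappa j=0$ along $[p,q]$ with $j(0)=0$ and $j'(0)=1$. Put $J(p,q)=1+j(s)$. This function has three standard properties:

- (a) $J(p,q)=J(q,p)\gtrsim e^{k_1s}$;
- (b) $J(p,r)\asymp J(p,q)J(q,r)$ when $q\in[p,r]$;
- (c) moving $p$ and $q$ a bounded distance changes $J$ by a bounded factor.

They are clear for hyperbolic metrics, where $j=\sinh$. In general, (a) follows from constancy of the Wronskian and Sturm comparison. For (b) and (c), note that on $[1,s]$ the function $u=j'/j$ lies between two positive constants, solves $u'+u^2+\kappa=0$, and has integral $\log J+O(1)$. Two such solutions satisfy
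$$(u_1-u_2)'=-(u_1+u_2)(u_1-u_2)-(\kappa_1-\kappa_2),$$
so $\int|u_1-u_2|\lesssim1+\int|\kappa_1-\kappa_2|$. The last integral vanishes in (b), and is bounded in (c) by Fact 2.

Now let $\sigma,\tau$ be the oriented unit-speed lifts at the first crossing, with $\sigma(0)=\tau(0)=p$. Let $t_-\le t_+$ be the times at which $\sigma$ crosses the first and last edges of $w$, so that $t_-\le D$ and $t_+\ge-D$. Let $t$ be either time. We claim that
$$\omega\, J(p,\sigma(t))\asymp1.$$
Since $\tau$ crosses the same edge in the same direction, $d(\sigma(t),\tau(t))\le2D$. Let $\sigma_\phi$, $0\le\phi\le\omega$, be the geodesics obtained by rotating $\sigma$ to $\tau$ about $p$. Each meets $[\sigma(t),\tau(t)]$, so $J(p,\sigma_\phi(t))\asymp J(p,\sigma(t))$ by (c).

The path $\phi\mapsto\dot\sigma_\phi(t)$ therefore has length $\lesssim\omega J(p,\sigma(t))$. Its ends are at least $\rho$ apart, by (G2) and the maximality of $w$. This gives the lower bound in the claim. The upper bound is trivial if $|t|\le D+1$. Otherwise $[\sigma(t),\tau(t)]$ stays at distance at least $|t|-D$ from $p$, and polar coordinates give
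$$2D\ge\int_0^\omega j_\phi(|t|-D)\,d\phi\gtrsim\omega J(p,\sigma(t)).$$
This proves the claim.

Multiplying the claims for $t_-$ and $t_+$ gives $\omega^{-2}\asymp J(\sigma(t_-),\sigma(t_+))$. The same holds for $\omega'$ and a segment reading $w'$. After a deck transformation, that segment contains a subsegment with endpoints within $D$ of $\sigma(t_\pm)$. By (G1), the rest of it has length $\gtrsim|w'|-|w|$. Properties (a)–(c) finish the proof. ∎

## 3 Haken sums

A *polygon* is a closed normal curve made of chords. We first show that an almost straight polygon is almost as short as a geodesic.

**Lemma 3.1.** *There is $\delta_2>0$ with the following property. Suppose a polygon has $N$ vertices, all in $K$, and turns by at most $\eta$ at each, where $N\eta\le\delta_2$. Then it is homotopic to a closed geodesic that reads the same cyclic word and is shorter by $O(N\eta^2)$.*

*Proof.* Slide the vertices along their edges by amounts $s\in\mathbb R^N$, and let $F(s)$ be the resulting length. We restrict to a Euclidean ball $|s|\le\rho_1$, where $\rho_1$ is a constant small enough that the vertices stay in fixed compact parts of the open edges.

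The ends of a chord move along geodesics transverse to it. So the second variation of its length is $\int (j'^2-\kappa j^2)$, where $j$ is the normal part of the variation field, and this is positive definite in the velocities of the two ends. By compactness, $\operatorname{Hess}F\ge\lambda I$ for a constant $\lambda>0$ independent of $N$. The first variation formula gives $|\nabla F(0)|\le\sqrt N\eta$. Therefore
$$F(s)\ge F(0)-\sqrt N\eta\,|s|+\tfrac\lambda2|s|^2\ge F(0)-\frac{N\eta^2}{2\lambda}.$$
If $\delta_2<\lambda\rho_1/2$, then $F>F(0)$ on the boundary of the ball, so $F$ has an interior minimum. At a critical point the polygon does not turn at any vertex. ∎

Let $\gamma_1,\dots,\gamma_n$ be simple closed geodesics, with repetitions allowed. Their *Haken sum* [Hak61] is the embedded normal multicurve with coordinates $x=\sum x(\gamma_i)$. Let $\ell(x)$ be the infimum of the lengths in its homotopy class. The inequality $\ell(x)\le\sum\ell(\gamma_i)$ expresses the well-known convexity of length (see [MR95] and [Mir08, Appendix A]). We need to estimate the difference from both sides.

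**Lemma 3.2.** *Let $\theta=\theta(\{\gamma_1,\dots,\gamma_n\})$, and let $N$ be the sum of the coordinates of $x$. There is a constant $\delta_3>0$ so that:*

1. $\sum\ell(\gamma_i)-\ell(x)\gtrsim\theta^2$;
2. *if $N\theta\le\delta_3$, then $\sum\ell(\gamma_i)-\ell(x)\lesssim N^2\theta^2$.*

*Proof.* (1) First, every system of normal curves with total coordinates $x$ has length at least $\ell(x)$. Indeed, perturb it so that its points on the edges are distinct, and replace its arcs by chords. Two crossing chords can be written $P_1Q_1$ and $P_2Q_2$ with $P_1,P_2$ on a common side. Replacing them by $P_1Q_2$ and $P_2Q_1$ keeps the system normal, preserves $x$, and strictly shortens it. After finitely many replacements the system is embedded.

Now take a crossing of angle $\theta$, at a point $p$, and reconnect the two strands according to their orientations. The new system is normal, has the same coordinates and length, and contains a path that turns by $\theta$ at $p$.

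Fix $r>0$ so that each disk of radius $r$ in $\widetilde Y$ centered over $K$ meets no vertex and at most one edge. Choose a disk about $p$, of radius between $r/2$ and $r$, that the path enters and leaves off the edges. Being normal, the path crosses an edge at most once in this disk. So replacing it there by a geodesic segment does not change the word that it reads. By comparison with curvature $-k_2^2$, this saves length $\gtrsim\theta^2$.

(2) Take $\delta_3<\rho$. By (G2), two chords of the $\gamma_i$ that meet in a closed triangle cut off the same corner, and their corresponding endpoints are $O(\theta)$ apart.

Fix a corner and list its chords, with multiplicity, as $P_1Q_1,\dots,P_aQ_a$. We regard $P_k$ and $Q_k$ as arclength coordinates on the two sides, increasing away from the corner. Choose the numbering and a permutation $\pi$ so that
$$P_1\le\dots\le P_a,\qquad Q_{\pi(1)}\le\dots\le Q_{\pi(a)}.$$
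Replace these chords by the chords $P_kQ_{\pi(k)}$. Chords at different corners are disjoint, so doing this at every corner gives a system of polygons homotopic to the Haken sum. Here the $k$-th endpoint on one side of an edge is joined to the $k$-th endpoint on the other.

We claim that
$$P_i=P_k\ \Rightarrow\ |Q_i-Q_{\pi(k)}|\lesssim\theta,\qquad\quad Q_i=Q_{\pi(k)}\ \Rightarrow\ |P_i-P_k|\lesssim\theta.\tag{3}$$
Suppose $P_i=P_k$. For each $j\le k$, either $Q_j\le Q_i$ or the chords $i$ and $j$ meet. In both cases $Q_j\le Q_i+O(\theta)$. Since this holds for $k$ indices, $Q_{\pi(k)}\le Q_i+O(\theta)$. The indices $j\ge k$ give the opposite inequality. The second implication is symmetric.

By (3) and (G1), each new chord makes an angle $O(\theta)$ with every one of the original geodesics through either of its endpoints. So the new polygons turn by $O(\theta)$ at each vertex. For small $\delta_3$, Lemma 3.1 shows that their total length is $\ell(x)+O(N\theta^2)$.

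It remains to compare the new chords with the old ones. Let $f(P,Q)$ be the length of $PQ$. Its second derivatives are bounded on the relevant compact intervals. Fix an orbit of $\pi$ and an index $k_0$ in it. By (3), $|Q_{\pi(k)}-Q_k|\lesssim\theta$ and $|P_{\pi(k)}-P_k|\lesssim\theta$, so $|P_k-P_{k_0}|\lesssim N\theta$ on the orbit. Hence
$$f(P_k,Q_{\pi(k)})-f(P_k,Q_k)=f(P_{k_0},Q_{\pi(k)})-f(P_{k_0},Q_k)+O(N\theta^2).$$
The main terms on the right cancel when summed over the orbit. There are $N$ chords in all, so the total length changes by $O(N^2\theta^2)$. ∎

*Proof of Proposition 1.7.* We may assume $\theta(\mathcal G)>0$. Let $\alpha,\beta\in\mathcal G$ cross at this angle. Write $\hat x(\gamma)=(x(\gamma),1)$, and choose $\gamma_1,\dots,\gamma_k\in\mathcal G'$ whose vectors $\hat x(\gamma_i)$ form a basis of the common span. All entries are integers of size $O(\ell)$, and $k\le E+1$. Cramer's rule gives integers $q\ge1$ and $n_i$, of size $\ell^{O(1)}$, with
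$$q\,\hat x(\alpha)+q\,\hat x(\beta)+\sum_{n_i<0}|n_i|\,\hat x(\gamma_i)=\sum_{n_i>0}n_i\,\hat x(\gamma_i).$$

The two sides describe two lists of geodesics with the same Haken sum, for which $N\le\ell^{O(1)}$. The last coordinate shows that the lists have equally many members. Every member has length $\ell$, so the lists have the same total length. Thus the difference estimated in Lemma 3.2 is the same for both.

If $N\theta(\mathcal G')\le\delta_3$, apply part (1) to the left list and part (2) to the right list. This gives $\theta(\mathcal G)\lesssim N\theta(\mathcal G')$. If $N\theta(\mathcal G')>\delta_3$, the same inequality holds because $\theta(\mathcal G)<\pi$. ∎

## 4 Controlling the number of languages

To prove Proposition 1.8, we realize each $m$-language $\mathcal L$ by at least $W(\mathcal L)$ multicurves of length $O(m)$. Recall that $M=2m+2$.

### 4.1 Weights

A *weight* is a function $\mu$ from words of length at most $M$ to nonnegative integers, satisfying

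- $\mu(\bar w)=\mu(w)$;
- $\mu(w)=\mu(Lw)+\mu(Rw)=\mu(wL)+\mu(wR)$ for $|w|<M$;
- $\mu(w^+)\mu(w^-)=0$ for $|w|\le M-2$.

Its *size* is the sum of its values on letters. For any system of closed normal curves, counting occurrences of words in both directions gives a function with the first two properties. By (1), it has the third if the system is embedded, or if its words of length at most $M$ all lie in one $m$-language.

**Lemma 4.1.** *Every weight is the counting function of an embedded normal multicurve.*

*Proof.* The values of $\mu$ on words of length two are corner numbers that match across the edges. They define an embedded normal multicurve, whose counting function is a weight agreeing with $\mu$ on words of length at most two.

These values determine a weight. Indeed,
$$\mu(w^+)-\mu(w^-)=\mu(Lw)-\mu(wL),$$
and one of the two nonnegative terms on the left vanishes. So $\mu(w^\pm)$ are determined by the values on shorter words. The same is then true of $\mu(LwL)$ and $\mu(RwR)$, and we conclude by induction on length. ∎

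**Lemma 4.2.** *Each $m$-language $\mathcal L$ has at most $2E+2$ cycles, and is the support of a weight $\mu_{\mathcal L}$ of size $O(m)$.*

*Proof.* Call a word $v$ of length less than $M$ *special* if $Lv,Rv\in\mathcal L$. If two distinct special words had the same length and first letter, their longest common prefix $u$ would satisfy $u^\pm\in\mathcal L$, contradicting (1). So there are at most $2E$ special words of each length. By induction, $\mathcal L$ has at most $2Ek$ words of length $k$.

Consider the Rauzy graph of $\mathcal L$. Its vertices are the words of length $M-1$, and each word of length $M$ is an edge directed from its prefix to its suffix. The two orientations of a geodesic with language $\mathcal L$ give two closed directed paths that cover the graph. Every vertex has in-degree one, except at most $2E$ that have in-degree two. So the first Betti number is at most $2E+2$. By (2), distinct cycles of $\mathcal L$ give edge-disjoint circuits, which proves the first assertion.

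Choose simple directed circuits one at a time, each containing an edge not yet covered, until all edges are covered. They are independent in homology, so there are at most $2E+2$ of them. Each has at most $2EM$ edges. They spell closed normal curves whose words of length at most $M$ together make up exactly $\mathcal L$. Let $\mu_{\mathcal L}$ be the counting function of these curves. ∎

### 4.2 From weights to short multicurves

*Proof of Proposition 1.8.* For a cycle $c$ of $\mathcal L$, let $\mu_c$ be the counting function of the closed normal curve given by one period of $c$. For integers $0\le n_c\le m/p_c$, put
$$\mu=\mu_{\mathcal L}+\sum_c n_c\,\mu_c.$$
This function has support $\mathcal L$, so it is a weight. By Lemma 4.2 its size is $O(m)$. Distinct cycles share no word of length $M$, by (2), so $\mu$ determines both $\mathcal L$ and the $n_c$. We have thus produced at least $\sum_{\mathcal L}W(\mathcal L)$ distinct weights.

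Let $\Gamma_\mu$ be the embedded multicurve given by Lemma 4.1. We claim that, for large $m$, each component of $\Gamma_\mu$ reads the same cyclic word as a closed geodesic.

Let $\gamma$ be a geodesic with language $\mathcal L$. For each position $i$ in the cyclic word of the component, the $2m+1$ letters centered at $i$ are read by some segment of $\gamma$. Let $z_i$ be the point where this segment crosses the middle edge. The segments for $i$ and $i+1$ have lifts that cross $2m$ consecutive edges together. By Fact 2 and (G1), these lifts are $O(e^{-\delta m})$-close near $z_i$ and $z_{i+1}$, for a constant $\delta>0$. So the polygon with vertices $z_i\in K$ turns by $O(e^{-\delta m})$ at each of its $O(m)$ vertices. Lemma 3.1 now proves the claim.

By the claim, the components of $\Gamma_\mu$ are essential, and $\mu$ is the counting function of their geodesic representatives. So the isotopy class of $\Gamma_\mu$ in $Y$ determines $\mu$. The polygons above show that this class has length $O(m)$.

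Finally, no component is peripheral. Since $\gamma$ is simple and nonperipheral, it misses some corner at each puncture; otherwise its innermost arcs there would close up. The multicurve $\Gamma_\mu$ misses the same corners.

Fact 4 therefore bounds the number of our weights by $O(m^d)$. ∎

## 5 Proof of the main Theorem 1.3

Choose $C_2$ so that $C_2\log\ell\ge\delta_1^{-1}\log(C_3^2\ell^{C_1})$ for all $\ell\geq 2$, and let $m\ge C_2\log \ell$. Fix an $m$-language $\mathcal L$, and let $\mathcal F$ be the family of simple closed geodesics with length $\ell$ and language $\mathcal L$. Assume it is nonempty. Every crossing word $w$ of $\mathcal F$ satisfies
$$|w|\ge M-1>2m,\tag{4}$$
since otherwise $w^+$ and $w^-$ would both lie in $\mathcal L$.

### 5.1 A binary tree

We build a finite binary tree of subfamilies, with root $\mathcal F$. A family $\mathcal G$ of pairwise disjoint geodesics is a leaf, and has at most $3g-3+\nu$ members.

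Otherwise $\mathcal G$ is a *node*. Choose a crossing of angle $\theta(\mathcal G)$, and choose a minimal crossing word $w$ of $\mathcal G$ contained in its word. The two children of $\mathcal G$ consist of the members in which $w^+$ occurs and the members in which it does not. By (1), $w^+$ occurs only in the first child and $w^-$ only in the second. So both children are nonempty, and $w$ is a crossing word of neither.

The *label* of the node consists of the first letter of $w$, the last letter of $w$, and the rank of $\mathcal G$. There are at most $T=(2E)^2(E+1)$ labels.

Suppose that $w$ is a subword of a cycle $c$ of $\mathcal L$, read in either direction. By (2) and (4), $w$ determines $c$, as well as the word $\hat w$ obtained by extending $w$ along $c$ by one letter at each end. We call the node *periodic along $c$* if moreover $\hat w\in\{w^+,w^-\}$.

Fix a path from the root to a leaf. Let $\mathcal G_0\supset\mathcal G_1\supset\cdots$ be its nodes and $w_0,w_1,\dots$ their words.

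**Lemma 5.1.** *Suppose that $i<j$ and that $\mathcal G_i$ and $\mathcal G_j$ have the same label. Then $\mathcal G_i$ is periodic along a cycle $c$, the word $w_j$ is a subword of $c$, and $|w_j|-|w_i|$ is a positive multiple of $p_c$ that is at most $m$.*

*Proof.* The word $w_j$ is a crossing word of $\mathcal G_i$ different from $w_i$. By Lemma 2.3, $w_i$ is both a proper prefix and a proper suffix of $w_j$. So $q=|w_j|-|w_i|$ is a period of $w_j$.

Let $\omega_i$ and $\omega_j$ be the angles of crossings in $\mathcal G_i$ and $\mathcal G_j$ with words $w_i$ and $w_j$. Recall that $w_j$ is a subword of the word of a crossing of angle $\theta(\mathcal G_j)$. Applying Lemma 2.4 twice, and then Proposition 1.7, gives
$$\theta(\mathcal G_j)\le C_3\,\omega_j\le C_3^2e^{-\delta_1q}\,\omega_i\le C_3^2e^{-\delta_1q}\,\theta(\mathcal G_i)\le C_3^2e^{-\delta_1q}\,\ell^{C_1}\,\theta(\mathcal G_j).$$
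Since $\theta(\mathcal G_j)>0$, we get $q\le m$.

Let $c$ be the $q$-periodic extension of $w_j$. By (4), $|w_j|\ge M-1+q$, so every subword of $c$ of length $M$ appears in $w_j$ and lies in $\mathcal L$. Thus $c$ is a cycle of $\mathcal L$, and $p_c$ divides $q$.

Write $\hat w_i=Aw_iB$ with $A,B\in\{L,R\}$, and let $A',B'$ be the opposite symbols. The word $w_j$ begins with $w_iB$ and ends with $Aw_i$. All four of its one-letter extensions occur in $\mathcal G_j$. Hence $A'w_iB$ and $Aw_iB'$ both occur in $\mathcal G_j$. Since $w_i$ is not a crossing word of $\mathcal G_j$, these two words are not the pair $w_i^\pm$. So that pair is $\{Aw_iB,\ A'w_iB'\}$, and $\mathcal G_i$ is periodic along $c$. ∎

### 5.2 Counting the leaves

At a node that is periodic along $c$, the word $\hat w$ occurs in exactly one child. We say that the path *leaves $c$* at this node if it passes to the other child.

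**Lemma 5.2.** *On a path from the root to a leaf:*

1. *at most $T$ nodes are not periodic;*
2. *at most $2Tm/p_c$ nodes are periodic along a given cycle $c$;*
3. *at most $2T$ of the nodes in (2) come after the first node at which the path leaves $c$.*

*Proof.* By Lemma 5.1, a node that is not periodic is the last one with its label. This gives (1).

Write $p=p_c$. Among the nodes periodic along $c$ with a given label, the word lengths are distinct, congruent modulo $p$, and within $m$ of each other. There are at most $1+m/p\le2m/p$ such nodes, which gives (2).

For (3), suppose the path leaves $c$ at $\mathcal G_i$, and that $\mathcal G_j$ is periodic along $c$ with $j>i$. Up to reversal, a subword of $c$ of length at least $n+p-1$ contains every subword of $c$ of length $n$. Since $w_j$ occurs in $\mathcal G_j$ and $\hat w_i$ does not, we get $|w_j|\le|w_i|+p$. Since $w_j$ and its reverse are crossing words of $\mathcal G_i$ and $w_i$ is minimal, we get $|w_j|>|w_i|-p$. This range contains two lengths in each residue class modulo $p$. So there are at most two such nodes with each label. ∎

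*Proof of Proposition 1.9.* We encode a path from the root to a leaf by two pieces of data.

- For each cycle $c$, we record the integer $a_c$ so that the path first leaves $c$ at its $a_c$-th node periodic along $c$. We put $a_c=0$ if it never leaves $c$.
- We record, in order, the child chosen at every node that is either not periodic, or periodic along a cycle that the path has already left.

These data allow us to retrace the path from the root. At a node periodic along a cycle $c$ that has not yet been left, the choice is dictated by $a_c$. At any other node, it is the next recorded choice.

By Lemma 4.2 there are at most $2E+2$ cycles. By Lemma 5.2, each $a_c$ takes at most $3Tm/p_c$ values, and at most $T+2T(2E+2)$ choices are recorded. So the tree has $O(W(\mathcal L))$ leaves. The leaves partition $\mathcal F$ into sets of bounded size, and hence $\#\mathcal F\lesssim W(\mathcal L)$. ∎

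*Proof of Theorem 1.3.* Only finitely many simple closed geodesics have length below a given bound, so we may assume that $\ell$ is large. Take $m=\lceil C_2\log\ell\rceil$. At most $\nu$ simple closed geodesics are peripheral, and we sort the others by their $m$-languages. Propositions 1.9 and 1.8 give
$$\mathfrak m(Y,\ell)\lesssim \nu+\sum_{\mathcal L}W(\mathcal L)\lesssim m^d\lesssim(\log\ell)^{6g-6+2\nu}.\qquad∎$$

## Appendix A. Large simple length multiplicity in variable curvature

We prove Theorem 1.4, so $S$ is closed and $d=6g-6$. We use the familiar device of altering a metric near chosen geodesics; compare [MPS12] for tori. There are $\asymp(\log\ell)^d$ simple geodesics of length at most a small multiple of $\log \ell$, and their lengths can be adjusted independently. Dehn twisting amplifies these adjustments.

For simple closed curves with intersection number $i(\alpha,\beta)>0$, and for $n\ge1$, every negatively curved metric satisfies the standard estimate
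$$\big|\ell(T_\beta^n\alpha)-n\,i(\alpha,\beta)\,\ell(\beta)\big|\le\ell(\alpha).\tag{5}$$
For the upper bound, insert $n$ turns around $\beta$ at each crossing with $\alpha$. For the lower bound, $\alpha$ and $T^n_\beta\alpha$ have representatives in minimal position whose union contains $n\,i(\alpha,\beta)$ edge-disjoint loops homotopic to $\beta$ [FM12, proof of Prop. 3.4]. Minimal position is unique up to ambient isotopy [FM12, Lemma 2.9], so the union of the two geodesics contains such loops too.

**Lemma A.1.** *Let $h$ be negatively curved, let $Z$ be a finite set of simple closed $h$-geodesics, and let $k\ge2$. There is $a>0$ so that, for every large $\ell$, there is a smooth function $u$ with these properties:*

1. *$u$ vanishes near the geodesics of $Z$, and $\|u\|_{C^k}\to0$ as $\ell\to\infty$;*
2. *$e^{2u}h$ is negatively curved and has at least $a(\log\ell)^d$ simple closed geodesics of length $\ell$.*

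*Proof.* Constants here may depend on $h$, $Z$ and $k$. Put $r=\ell^{-1/(k+3)}$, and define $R$ by $r=e^{-AR}$, where $A$ is a large constant chosen below. Let $\beta_1,\dots,\beta_N$ be the simple closed geodesics of length at most $R$ that are not in $Z$. Then $N\asymp R^d\asymp(\log\ell)^d$. We may assume that the members of $Z$ have length at most $R$.

*Separating the geodesics.* Let $\sigma,\tau$ be distinct lifts of closed geodesics of lengths $s,s'\le R$, with corresponding translations $U,V$. We claim that their tangent vectors are everywhere at least $e^{-CR}$ apart, for a constant $C$. Otherwise, for large $C$, they can be parametrized to stay within $\epsilon$ of each other on $[0,2R]$, where $\epsilon$ is a fifth of the systole. Then $UV\sigma(0)$ and $VU\sigma(0)$ are both within $2\epsilon$ of $\sigma(s+s')$. This forces $UV=VU$, so the axes coincide, a contradiction.

Fix a unit segment in a lift of $\beta_i$. Its points within $3r$ of another lift of a curve in $Z\cup\{\beta_1,\dots,\beta_N\}$ form an interval, by convexity of the distance function. By the claim, this interval has length $O(re^{CR})$. Only $O(R^{d+1})$ lifts pass nearby. If $A>C$ and $\ell$ is large, the intervals do not cover the segment. So there is $p_i\in\beta_i$ whose $3r$-disk meets the union of all these curves only in one diameter, which lies in $\beta_i$.

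*Perturbing the metric.* Fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. The functions $\varphi_i=\chi(d(p_i,\cdot)/r)$ have disjoint supports. Put $\varepsilon=r^{k+1}$. For $t\in[-\varepsilon,\varepsilon]^N$, let $u_t=\sum t_i\varphi_i$, and let $\ell_t$ denote geodesic length in $e^{2u_t}h$. Since $\|u_t\|_{C^k}\lesssim r$, these metrics are negatively curved for large $\ell$.

Along $\beta_i$ the gradient of $u_t$ is tangent to $\beta_i$, so $\beta_i$ remains a geodesic. Its length is $\int_{\beta_i}e^{t_i\varphi_i}$. Hence
$$\pm\big(\ell_t(\beta_i)-\ell_0(\beta_i)\big)\ge\tfrac12\varepsilon r\qquad\text{when }t_i=\pm\varepsilon.\tag{6}$$

*Twisting.* From a fixed finite filling collection of simple curves, choose $\alpha_i$ with $b_i=i(\alpha_i,\beta_i)>0$. Then $b_i\lesssim R$. Put
$$n_i=\Big\lfloor\frac{\ell}{b_i\,\ell_0(\beta_i)}\Big\rfloor,\qquad\gamma_i=T_{\beta_i}^{n_i}\alpha_i.$$
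By (5), uniformly in $t$,
$$\ell_t(\gamma_i)-\ell=n_ib_i\big(\ell_t(\beta_i)-\ell_0(\beta_i)\big)+O(R^2).$$
We have $n_ib_i\ge\ell/2R$. By (6), on the faces $t_i=\pm\varepsilon$ the main term has size at least $\ell\varepsilon r/4R=e^{AR}/4R$, which dominates the error. So the continuous function $\ell_t(\gamma_i)-\ell$ is positive when $t_i=\varepsilon$ and negative when $t_i=-\varepsilon$.

By the Poincaré–Miranda theorem, $N$ continuous functions on a cube with these signs on opposite faces have a common zero. Thus some $t$ satisfies $\ell_t(\gamma_i)=\ell$ for all $i$. The simple curves $\gamma_i$ are pairwise non-isotopic, because $\gamma_i$ and $\gamma_j$ have different lengths when $t_i=\varepsilon$ and $t_j=-\varepsilon$. Take $u=u_t$. ∎

*Proof of Theorem 1.4.* Fix $k_0\ge2$ and a small $\epsilon>0$, and apply Lemma A.1 repeatedly. At step $j$, use the metric $e^{2(u_1+\dots+u_{j-1})}h$, take $k=k_0+j$, and let $Z$ consist of all the equal-length geodesics produced at earlier steps. The lemma provides a constant $a_j$. Choose $\ell_j\ge j$ so large that $\psi(\ell_j)\ge1/a_j$ and that the resulting function satisfies $\|u_j\|_{C^{k_0+j}}\le2^{-j}\epsilon$, with norms measured using $h$.

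The sum $u=\sum u_j$ is smooth and has $\|u\|_{C^{k_0}}\le\epsilon$. For suitable $k_0$ and $\epsilon$, the metric $h'=e^{2u}h$ is negatively curved and lies in the given neighborhood of $h$. The tail $\sum_{i>j}u_i$ vanishes with all its derivatives along the geodesics produced at step $j$. These therefore remain simple closed geodesics of length $\ell_j$ for $h'$, and there are at least $(\log\ell_j)^{6g-6}/\psi(\ell_j)$ of them. ∎
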